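# Tilting modules for $SL_3$ have intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime $p$. We determine the logarithm of the dimension of every indecomposable tilting module for $SL_3$ in characteristic $p$, up to a constant factor. Along the walls of the dominant chamber the dimension is $n^{\Theta(\log n)}$, so it is neither polynomial nor exponential in the highest weight. Consequently the largest decomposition number of the symmetric group $S_n$ for partitions with at most three rows is $n^{\Theta(\log n)}$. This settles, for every $p$, the growth problem raised by the billiards conjecture of Lusztig and Williamson.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $T(a,b)$ be the indecomposable tilting module for $SL_3$ with highest weight $a\omega_1+b\omega_2$.

### Previous work

For $SL_2$, Donkin's tensor product formula [Do] gives all tilting characters. It underlies Andersen's calculation of the dimensions of simple Temperley–Lieb modules [An]. In that case tilting dimensions grow polynomially (see [COT]), and the decomposition numbers for two-row partitions are $0$ or $1$ [Jam].

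For $SL_3$, Donkin's formula says nothing about two infinite strips along the walls of the dominant chamber. J. G. Jensen [JG] and Parker [Pa] computed an initial range of these strips. The general character formula in terms of $p$-Kazhdan–Lusztig polynomials [AMRW, RW] does not by itself show how large the modules are.

Lusztig and Williamson [LW] conjectured a formula for the "second generation" approximation to these characters. Their conjecture implied that three-row decomposition numbers grow at least exponentially. L. T. Jensen [JL] found by computer that the conjecture needs a correction, and his corrected version no longer implies exponential growth. The second generation is only expected to bound the true characters from below, so the true growth rate remained undetermined. To my knowledge, the best proved bounds were polynomial from below and exponential from above.

### Results

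Since $T(b,a)=T(a,b)^*$, we may assume $a\ge b$.

**Theorem A.** For every prime $p$ there are constants $c,C>0$ such that, for all $a\ge b\ge0$,
$$c\,g(a,b)\le \log\dim T(a,b)\le C\,g(a,b),\qquad g(a,b)=\log(a+1)+\Big(\log\frac{a+1}{b+1}\Big)^2 .$$
In particular, $\dim T(n,0)=n^{\Theta(\log n)}$.

The lower bound is explicit. Let $\mathrm{Par}_p(m)$ be the number of partitions of $m$ into powers of $p$. Mahler [Ma] proved that $\mathrm{Par}_p(m)=m^{(1/2+o(1))\log_p m}$.

**Theorem B.** For all $n\ge0$ we have $\dim T(n,0)\ge 3^{1-p}\,\mathrm{Par}_p(\lfloor n/2p\rfloor)$.

Write $S^\lambda$ and $D^\mu$ for the Specht modules and the simple modules of $kS_n$.

**Corollary C.** Fix $p$.

1. If $n\geq2$ and $\lambda\vdash n$ has at most three rows, then $[S^\lambda:D^\mu]\le n^{C\log n}$ for all $\mu$. For some such $\lambda$, the trivial module has multiplicity at least $n^{(1/2-o(1))\log_p n}$ in $S^\lambda$.
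2. The $kS_n$-module $(k^3)^{\otimes n}$ has composition length $n^{\Theta(\log n)}$.
3. For every reductive group with a Levi subgroup of type $A_2$, the dimension of $T(\lambda)$ is not bounded by any polynomial in $\lambda$.

We do not prove an upper bound in higher rank, and we do not determine the optimal constants in Theorem A.

### Method

For the lower bound we find, inside $T(n,0)$, an acyclic resolution of a character of a Borel subgroup of $SL_2$. The resulting cohomology groups are among those studied in [EHP].

For the upper bound we estimate entire minimal tilting complexes [Gr]. We measure their terms by quantum dimensions at $p$-power roots of unity, which are the Frobenius–Perron dimensions of [BEO]. Passing from $p^{r-1}$ to $p^r$ costs only a polynomial factor, and after $O(\log n)$ steps the quantum dimension is comparable to the dimension.

The key step recovers a tilting module from its Tate resolution, in the spirit of [AB]. That resolution can be computed from a small induced module. The co-t-structures of Achar and Hardesty [AH] suggested this approach, although their results are not used.

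## 2. Preliminaries

Let $G=SL_3$, with natural module $V=\langle v_1,v_2,v_3\rangle$, and let $B$ be the lower triangular Borel subgroup. The positive roots are $\alpha=(2,-1)$, $\beta=(-1,2)$ and $\gamma=\rho=(1,1)$. Let $x,y,z\in\operatorname{Lie}B$ be the matrix units of weights $-\alpha,-\beta,-\gamma$.

Modules are rational and finite-dimensional. We write $M\mid M'$ if $M$ is isomorphic to a direct summand of $M'$, and $Y(\chi)$ for the twist of $Y$ by a character $\chi$. The letter $C$ denotes positive constants that **depend only on $p$** and may change from line to line.

Put $|(a,b)|=\max(|a|,|b|,|a+b|)$. This norm is invariant under the Weyl group, and roots have norm $2$. Let $|M|$ be the largest norm of a weight of $M$.

We use the following standard facts; see [Ja, Part II, Chapters 3–6 and E].

**(F1)** Tilting modules are closed under tensor products, duals, summands and restriction to Levi subgroups. If $\lambda$ is a maximal weight of a tilting module $T$, then $T(\lambda)\mid T$. Also $H^i(G,T\otimes\nabla(\lambda))=0$ for $i>0$. These statements hold for all reductive groups.

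**(F2)** For restricted $\lambda$ we have $L(\lambda+p\mu)=L(\lambda)\otimes L(\mu)^{(1)}$. The Steinberg module $\mathrm{St}=\nabla((p-1)\rho)$ is self-dual and tilting. It is free of rank one over the restricted enveloping algebra of $\langle x,y,z\rangle$. Moreover $\mathrm{St}\otimes\nabla(\mu)^{(1)}=\nabla((p-1)\rho+p\mu)$, so $\mathrm{St}\otimes T^{(1)}$ is tilting whenever $T$ is.

**(F3)** If all coordinates of $\lambda$ lie in $[p-1,2p-2]$, then $T(\lambda+p\mu)=T(\lambda)\otimes T(\mu)^{(1)}$. This is Donkin's formula [Do]. It holds for $p\ge2h-4$, where $h$ is the Coxeter number [BNPS]. So it holds for $SL_2$ and $SL_3$ in every characteristic.

**(F4)** For $GL_3$, write $[s,t,u]$ for the Weyl character of the weight $(s,t,u)-(2,1,0)$. It is alternating in $s,t,u$. By the linkage principle, modules decompose according to the multiset of residues of $s,t,u$ modulo $p$. The module $V\otimes\nabla(\lambda)$ has a good filtration whose factors are obtained by raising one entry by $1$. For $V^*\otimes\nabla(\lambda)$ one lowers an entry instead.

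We also use Kempf's vanishing theorem, the tensor identity, Serre duality and the strong linkage principle.

### Quantum dimensions

For $r\ge1$, let $\delta_r(M)$ be the value of the character of $M$ at $\operatorname{diag}(e^{i\theta},1,e^{-i\theta})$, where $\theta=\pi/p^r$. It depends only on the restriction of $M$ to $SL_2=SL\langle v_1,v_3\rangle$, and we use the same notation for $SL_2$-modules.

The function $\delta_r$ is real, additive, multiplicative and invariant under duality. It satisfies $|\delta_r(M)|\le\dim M$ and
$$\delta_r(M^{(1)})=\delta_{r-1}(M)\quad(r\ge2),\qquad \delta_r(M)\ge\tfrac12\dim M\quad\text{if }p^r\ge3|M|. \tag{2.1}$$

**Lemma 2.1.**

1. $\delta_r(T)\ge0$ for every tilting module $T$.
2. For $SL_2$, we have $\delta_1(T(m))=0$ if and only if $m\ge p-1$. In that case $T(m)$ is free over $k[z]/(z^p)$.
3. $\delta_1(\mathrm{St})=0$, and $\delta_r(\mathrm{St})>0$ for $r\ge2$.

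*Proof.* By (F1) it suffices to prove (1) for $SL_2$. There
$$\delta_r(T(m))=\frac{\sin (m+1)\theta}{\sin\theta}\quad(0\le m<p),\qquad \delta_r(T(p-1+i))=2\cos(i\theta)\frac{\sin p\theta}{\sin\theta}\quad(0<i<p).$$
For $r\ge2$ these numbers are positive. For $r=1$ they are positive for highest weights at most $p-2$, and zero otherwise. Now (F3), (2.1) and induction on $r$ give (1) and the first claim of (2). If $m\ge p-1$, then $T(m)\mid T(p-1)\otimes T(m-p+1)$, which is free over $k[z]/(z^p)$.

Part (3) follows from Weyl's formula, which gives
$$\delta_r(\mathrm{St})=\Big(\frac{\sin(p\theta/2)}{\sin(\theta/2)}\Big)^2\frac{\sin p\theta}{\sin\theta}.\qquad\square$$

Throughout, put $w(2m)=pm$ and $w(2m+1)=pm+1$ for $m\ge0$. The function $w$ is strictly increasing, and $w(i)\le pi/2$.

## 3. The lower bound

Let $n\equiv-1\pmod p$. Let $T\mid V^{\otimes n}$ be the indecomposable tilting $GL_3$-module with highest weight $(n,0,0)$. Its restriction to $G$ is $T(n,0)$.

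**Lemma 3.1.** $\delta_1(T)\le\delta_1(S^{p-1}V)$.

*Proof.* For a module $M$ in one linkage class, let $F_iM$ be the component of $V\otimes M$ in the class obtained by replacing a residue $i$ by $i+1$. The functor $\Theta=F_0F_{p-1}\cdots F_1$ preserves the class with residues $\{1,1,0\}$. If $s\equiv t\equiv1$ and $u\equiv0$ modulo $p$, then
$$\Theta[s,t,u]=[s+p,t,u]+[s,t+p,u]+[s+p-1,t,u+1]+[s,t+p-1,u+1].$$
We claim that $\Theta$ preserves $\delta_1$ on this class.

Put $q=e^{i\pi/p}$ and $R(s)=(q^s,1,q^{-s})$. Up to a fixed nonzero factor, $\delta_1[s,t,u]$ equals $\det(R(s),R(t),R(u))$. Note that $R(s+2p)=R(s)$ and $R(s)+R(s+p)=(0,2,0)$.

If $s\equiv t\pmod{2p}$, then $\delta_1[s,t,u]=0$, and the values of the four terms cancel in pairs.

Otherwise $t\equiv s+p\pmod{2p}$. By antisymmetry we may assume $u+1\equiv s\pmod{2p}$. The first, second and fourth terms then have value zero. Since $R(t-1)=R(s)+R(t)-R(s-1)$, the third has value
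$$\delta_1[t-1,t,s]=\delta_1[s,t,s-1]=\delta_1[s,t,u].$$
This proves the claim.

The module $S^{p-1}V$ is a summand of $V^{\otimes(p-1)}$ and has character $[p+1,1,0]$. Write $n=p-1+mp$. Then $\Theta^m(S^{p-1}V)$ is a summand of $V^{\otimes n}$. Raising the first entry at every step shows that $\nabla(n,0,0)$ is one of its good filtration factors. Hence $T\mid\Theta^m(S^{p-1}V)$, and Lemma 2.1(1) finishes the proof. $\square$

Let $T_s$ be the sum of the weight spaces of $T$ with third coordinate $s$. Then $T_s=0$ for $s<0$, and $zT_s\subset T_{s+1}$.

**Lemma 3.2.** There is a vector $v$ of weight $(0,n,0)$ such that
$$0\to kv\to T_0\xrightarrow{z}T_1\xrightarrow{z^{p-1}}T_p\xrightarrow{z}T_{p+1}\xrightarrow{z^{p-1}}T_{2p}\to\cdots \tag{3.1}$$
is exact.

*Proof.* Restrict $T$ to the Levi subgroup $GL\langle v_1,v_3\rangle\times GL\langle v_2\rangle$. Let $0\le t\le p-2$. The part of $T$ with middle coordinate $n-t$ is a tilting module with highest weight $(t,n-t,0)$, because that weight occurs in $S^nV=\nabla(n,0,0)$. So it has the summand
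$$J_t=S^t\langle v_1,v_3\rangle\otimes v_2^{\,n-t}.$$
We have $\sum_{t=0}^{p-2}\delta_1(J_t)=\delta_1(S^{p-1}V)$. By Lemmas 3.1 and 2.1, all remaining summands of $T$ are free over $k[z]/(z^p)$.

The free summands contribute exact complexes to (3.1). For $1\le t\le p-2$, the module $J_t$ is a single Jordan block in degrees $0,\dots,t$. It contributes an isomorphism from a line in $T_0$ to a line in $T_1$. Only $J_0=kv$ remains. $\square$

**Proof of Theorem B.** Suppose first that $n\equiv-1\pmod p$. Let $G'=SL\langle v_1,v_2\rangle$, with lower triangular Borel subgroup $B'$ and unipotent radical $U'\cong\mathbb G_a$ of $B'$. Identify the weights of $G'$ with integers.

Each $T_s$ is a tilting $G'$-module. The operator $z$ commutes with $U'$ and has weight $-1$, and $v$ has weight $-n$. Put $m=\lfloor n/2p\rfloor$ and $e=n-2pm\ge0$. After twisting, (3.1) is a resolution of the $B'$-module $k(-2pm)$ with $j$-th term $T_{w(j)}(w(j)+e)$.

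These terms are $B'$-acyclic. Indeed, Kempf's theorem and (F1) give
$$H^i(B',T_s(s+e))=H^i(G',T_s\otimes\nabla(s+e))=0\qquad(i>0).$$
Therefore
$$\dim T\ \ge\ \sum_j\dim T_{w(j)}\ \ge\ \sum_j\dim H^j(B',k(-2pm)).$$

The last sum is the dimension of the weight space of weight $2pm$ in $H^*(U',k)$. This algebra contains a polynomial algebra on generators of weights $2p,2p^2,2p^3,\dots$ [Ja, I.4.27]. Counting monomials gives $\dim T\ge\mathrm{Par}_p(m)$.

For general $n$, choose $n'\equiv-1\pmod p$ with $n\le n'<n+p$. Then $T(n',0)\mid V^{\otimes(n'-n)}\otimes T(n,0)$. Since $\mathrm{Par}_p$ is nondecreasing, the theorem follows. $\square$

## 4. Measuring tilting complexes

### Minimal complexes

Let $\mathcal T$ be the category of tilting $G$-modules. The natural functor from $K^b(\mathcal T)$ to $\mathcal D=D^b(G\text{-mod})$ is an equivalence (see [Gr, §1]). It respects tensor products and duals, and we identify the two categories.

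A complex over $\mathcal T$ is *minimal* if its differentials lie in the radical of $\mathcal T$. This means that no component of a differential between indecomposable summands is an isomorphism. By Gaussian elimination, every complex $K$ over $\mathcal T$ is the direct sum of a minimal complex and a contractible one. This includes unbounded complexes, since each term is modified only finitely often.

Let $h^j(K)\in\mathcal T$ be the degree $j$ term of the minimal complex. Equivalently, it is the $j$-th cohomology of $K$ in the semisimple category $\mathcal T/\mathrm{rad}$. So it is a homotopy invariant, and $h^j(K)\mid K^j$. For a distinguished triangle $K'\to K\to K''\to$ and $T\in\mathcal T$, we have
$$h^j(K)\mid h^j(K')\oplus h^j(K''),\qquad h^j(T\otimes K)\mid T\otimes h^j(K). \tag{4.1}$$

**Lemma 4.1.** Let $M$ be a $G$-module. Then $|h^j(M)|\le|M|$ for all $j$, and $h^j(M)=0$ for $|j|>\frac23|M|$.

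*Proof.* The module $M$ lies in the triangulated subcategory generated by the $T(\lambda)$ with $|\lambda|\le|M|$. This gives the first claim.

For $a\ge1$ there is an exact Koszul complex
$$0\to S^{a-3}V\to\Lambda^2V\otimes S^{a-2}V\to V\otimes S^{a-1}V\to S^aV\to0,$$
where negative symmetric powers are zero. By (4.1) and induction, $h^j(S^aV)=0$ for $j<-2a/3$. The same holds for $S^aV^*$.

The variety $G/B$ is a divisor of bidegree $(1,1)$ in $\mathbb P^2\times\mathbb P^2$. This gives exact sequences
$$0\to S^{a-1}V\otimes S^{b-1}V^*\to S^aV\otimes S^bV^*\to\nabla(a,b)\to0.$$
Hence $h^j(\nabla(\lambda))=0$ for $j<-\frac23|\lambda|$.

Finally, $h^j(L(\lambda))\mid h^j(\nabla(\lambda))\oplus h^{j-1}(\nabla(\lambda)/L(\lambda))$. Induction on $\lambda$ gives the same vanishing for $L(\lambda)$, and then (4.1) gives $h^j(M)=0$ for $j<-\frac23|M|$. Positive degrees follow by duality. $\square$

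### Four size functions

Let $\mathcal P\subset\mathcal T$ be the tensor ideal consisting of all summands of modules $\mathrm{St}\otimes T$ with $T\in\mathcal T$.

Let $P$ be the bar complex with $(\mathrm{St}\otimes\mathrm{St}^*)^{\otimes(i+1)}$ in degree $-i$, for $i\ge0$. Its differential is the alternating sum of the evaluation maps. Evaluation also gives a map $P\to k$. Define
$$Q=\operatorname{Cone}(P\to k),\qquad \widehat P=\operatorname{Cone}(P\to P^*),$$
where the second map is the composite $P\to k\to P^*$.

The map $\mathrm{ev}\otimes1:\mathrm{St}\otimes\mathrm{St}^*\otimes\mathrm{St}\to\mathrm{St}$ is split by coevaluation. Applying this splitting to the last factor, with alternating signs, contracts $Q\otimes\mathrm{St}$. Together with duality, this shows that both maps
$$P\otimes\mathrm{St}\to\mathrm{St}\to P^*\otimes\mathrm{St} \tag{4.2}$$
are homotopy equivalences.

Fix $r\ge1$. For $X\in\mathcal D$ define
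$$c_j(X)=\delta_r(h^j(X)),\qquad \varphi_j(X)=\delta_r(h^j(P\otimes X)),$$
$$\sigma_j(X)=\delta_r(h^j(Q\otimes X)),\qquad \tau_j(X)=\delta_r(h^j(\widehat P\otimes X)).$$
We suppress $r$ from the notation. **All constants below are independent of $r$.**

Let $f$ be any of $c,\varphi,\sigma,\tau$. Lemma 2.1, (4.1) and (4.2) give the following rules.

* **(S1)** The function $f_j$ is nonnegative and additive on direct sums, and $f_j(X[1])=f_{j+1}(X)$. For a triangle $X'\to X\to X''\to$ we have $f_j(X)\le f_j(X')+f_j(X'')$.
* **(S2)** For $Z\in\mathcal D$, we have $f_j(Z\otimes X)\le\sum_i\dim h^i(Z)\,f_{j-i}(X)$.
* **(S3)** We have $c_j(X)\le\varphi_j(X)+\sigma_j(X)$ and $\tau_j(X)\le\varphi_{j+1}(X)+\varphi_{-j}(X^*)$.
* **(S4)** If $X$ is a summand of $\mathrm{St}\otimes X'$ for some $X'\in\mathcal D$, then $\varphi_j(X)=c_j(X)$ and $\sigma_j(X)=\tau_j(X)=0$.

For (S2), filter the minimal complex of $Z$ by its terms. For (S3), use the triangles defining $Q$ and $\widehat P$.

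Put $s_0(N)=1$, and for $r\ge1$ put
$$s_r(N)=\max_{|\lambda|\le N}\ \sum_j\delta_r\big(h^j(L(\lambda))\big).$$
The next two sections bound $\varphi$ and $\sigma$ in terms of $s_{r-1}$.

## 5. The bound for $\varphi$

For a $B$-module $Y$ put $f_j(Y)=f_j(R\mathrm{Ind}_B^GY)$. These functions are subadditive on short exact sequences. The notation is consistent, because $R\mathrm{Ind}_B^GM=M$ for a $G$-module $M$.

The modules $H^i(\chi)=R^i\mathrm{Ind}_B^Gk(\chi)$ vanish unless $0\le i\le3$. They satisfy
$$|H^i(\chi)|\le|\chi|,\qquad \dim H^i(\chi)\le C(1+|\chi|)^4. \tag{5.1}$$
For the first inequality, strong linkage [Ja, II.6.13] shows that every composition factor $L(\mu)$ satisfies $|\mu+\rho|\le|\chi+\rho|$, and $|\mu+\rho|=|\mu|+2$. The second inequality follows by viewing $G/B$ as a divisor in $\mathbb P^2\times\mathbb P^2$.

### Periodic resolutions

Let $\mathrm{St}_\alpha$ and $\mathrm{St}_\beta$ be the $p$-dimensional Steinberg modules of the two minimal parabolic subgroups containing $B$. Their highest weights are $(p-1)\omega_1$ and $(p-1)\omega_2$. Define $B$-modules
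$$E_\alpha=\mathrm{St}_\alpha(-(p-1)\omega_1),\qquad E_\beta=\mathrm{St}_\beta(-(p-1)\omega_2),$$
$$E_{\alpha\beta}=E_\alpha\otimes E_\beta,\qquad E_G=\mathrm{St}(-(p-1)\rho).$$

**Lemma 5.1.** Let $(E',E,\eta)$ be one of the triples
$$(k,E_\alpha,\alpha),\quad(k,E_\beta,\beta),\quad(E_\alpha,E_{\alpha\beta},\beta),\quad(E_\beta,E_{\alpha\beta},\alpha),\quad(E_{\alpha\beta},E_G,\gamma).$$
Then there is an exact sequence of $B$-modules
$$0\to E'(-p\eta)\to E(-\eta)\to E\to E'\to0. \tag{5.2}$$

*Proof.* The operator $x$ acts on $E_\alpha$ as one Jordan block of size $p$. It defines a $B$-map $E_\alpha(-\alpha)\to E_\alpha$, since the root subgroups of $-\beta$ and $-\gamma$ act trivially. This proves the first case, and the second is symmetric. Tensoring these two sequences with $E_\beta$ and $E_\alpha$, respectively, gives the fourth and third cases.

The element $z$ is centralised by the unipotent radical of $B$. So it defines a $B$-map $E_G(-\gamma)\to E_G$. By (F2), the cokernel has a basis $x^iy^jv$ with $0\le i,j<p$, where $v$ has weight $0$.

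The module $E_{\alpha\beta}$ has a basis of the same form, with the same action of the torus and of $x,y,z$. On both modules, all divided powers of root vectors of order at least $p$ act as zero, for weight reasons. Hence the cokernel is isomorphic to $E_{\alpha\beta}$.

Since $E_G$ is free over $k[z]/(z^p)$, the operator $z^{p-1}$ identifies $E_{\alpha\beta}(-p\gamma)$ with the kernel. $\square$

**Proposition 5.2.** Let $r,N\ge1$, and let $M$ be a $G$-module. If $|M|\le N$ and $|j|\le N$, then
$$\varphi_j(M)\le CN^7\,\dim M\cdot s_{r-1}(CN).$$

*Proof.* For $r=1$ we have $\varphi_j=0$, because $\delta_1$ vanishes on $\mathcal P$. Assume $r\ge2$.

*Step 1: tensor products with $\mathrm{St}$.* Let $\lambda=\lambda_0+p\mu$ with $\lambda_0$ restricted, so $|\mu|\le|\lambda|/p$. Let $K_0$ and $K_1$ be the minimal complexes of $L(\lambda_0)$ and $L(\mu)$. By (F2),
$$K_0\otimes\mathrm{St}\otimes K_1^{(1)}$$
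is a complex of tilting modules representing $\mathrm{St}\otimes L(\lambda)$. There are only $p^2$ choices of $\lambda_0$. Using (2.1), Lemma 4.1 and a composition series, we obtain for every $G$-module $M'$
$$c_j(\mathrm{St}\otimes M')\le C\dim M'\cdot s_{r-1}(|M'|)\quad\text{for all }j, \tag{5.3}$$
$$h^j(\mathrm{St}\otimes M')=0\quad\text{for }j>\tfrac2{3p}|M'|+C. \tag{5.4}$$

*Step 2: vanishing.* Filtering $P$ by its terms gives
$$h^j(P\otimes M')\ \Big|\ \bigoplus_{i\ge0}h^{j+i}(P^{-i}\otimes M').$$
Only a finite filtration is needed here, since $P^{<-m}\otimes M'$ has no term in degree $j$ when $m$ is large. Each $P^{-i}$ is the tensor product of $\mathrm{St}$ with a tilting module. So $\varphi_j(M')=0$ in the range (5.4). By (5.1), it follows that every $B$-module $Y$ satisfies
$$\varphi_j(Y)=0\quad\text{for }j>\tfrac2{3p}|Y|+C. \tag{5.5}$$

*Step 3: resolving a character.* Splicing $m$ twists of (5.2) gives, for all $j$ and $\chi$,
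$$\varphi_j(E'(\chi))\le\sum_{i=0}^{2m-1}\varphi_{j+i}\big(E(\chi-w(i)\eta)\big)+\varphi_{j+2m}\big(E'(\chi-pm\eta)\big).$$
We have $\frac2{3p}|pm\eta|=\frac43m$, which grows more slowly than $2m$. By (5.5), the last term vanishes for large $m$.

Apply this successively to the first, third and fifth triples of Lemma 5.1. The result is
$$\varphi_j(k(\chi))\le\sum_{i_1,i_2,i_3\ge0}\varphi_{j+i_1+i_2+i_3}\Big(E_G\big(\chi-w(i_1)\alpha-w(i_2)\beta-w(i_3)\gamma\big)\Big).$$

Now assume $|\chi|,|j|\le N$, and put $I=i_1+i_2+i_3$. The $B$-module in the corresponding summand has norm at most $N+pI+C$. By (5.5), that summand vanishes unless
$$j+I\le\tfrac23I+\tfrac2{3p}N+C.$$
This forces $I\le CN$, so at most $CN^3$ summands are nonzero.

By the tensor identity,
$$R\mathrm{Ind}_B^GE_G(\chi')=\mathrm{St}\otimes R\mathrm{Ind}_B^Gk(\chi'-(p-1)\rho).$$
So (S4), (5.1) and (5.3) bound each nonzero summand by $CN^4s_{r-1}(CN)$. Hence $\varphi_j(k(\chi))\le CN^7s_{r-1}(CN)$.

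Finally, the restriction of $M$ to $B$ is filtered by $\dim M$ characters of norm at most $N$. $\square$

## 6. The bound for $\sigma$

Call a $G$-module $M$ *pure* if there is an integer $d$ such that $h^j(M)\in\mathcal P$ for all $j\ne d$. Purity is preserved by duals, by summands and by tensoring with tilting modules.

The following lemma is the key to the upper bound. Combined with (S3), it bounds $\sigma$ in terms of $\varphi$.

**Lemma 6.1.** Let $M$ be pure. If $r\ge2$, then $\sigma_j(M)\le\tau_j(M)$ for all $j$. If $r=1$, then $\sigma_j(M)\le\dim M$ for all $j$.

*Proof.* Let $r=1$. Since $\varphi=0$, the triangle defining $Q$ gives $\sigma_j(M)\le c_j(M)$. Now $c_j(M)=0$ for $j\ne d$. Taking Euler characteristics gives $c_d(M)=|\delta_1(M)|\le\dim M$.

Let $r\ge2$. Write $h^d(M)=A\oplus A'$, where $A'\in\mathcal P$ and $A$ has no nonzero summand in $\mathcal P$. By (S1) and (S4), the terms in $\mathcal P$ can be discarded:
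$$\sigma_j(M)=\sigma_{j-d}(A),\qquad\tau_j(M)=\tau_{j-d}(A).$$
So it suffices to treat $A$.

Let $K$ and $J$ be the minimal complexes of $P\otimes A$ and $P^*\otimes A$. Their terms lie in $\mathcal P$. The complex $K$ lives in degrees $\le0$, and $J$ lives in degrees $\ge0$. The maps $P\to k\to P^*$ induce chain maps $K\to A\to J$.

The modules $K^0$ and $A$ have no common indecomposable summand. So the map $K^0\to A$ lies in the radical, and hence so does the composite $K^0\to J^0$. The two cones
$$\cdots\to K^{-1}\to K^0\to A\to0,\qquad\qquad\cdots\to K^{-1}\to K^0\to J^0\to J^1\to\cdots$$
are therefore minimal. They represent $Q\otimes A$ and $\widehat P\otimes A$, with $A$ and $J^0$ in degree $0$.

It remains to show that $\delta_r(A)\le\delta_r(J^0)$. By (4.2), the complex $\mathrm{St}\otimes J$ is homotopy equivalent to $\mathrm{St}\otimes A$. Hence $\mathrm{St}\otimes A\mid\mathrm{St}\otimes J^0$. Apply $\delta_r$ and divide by $\delta_r(\mathrm{St})>0$. $\square$

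### A family of small pure modules

Let $\Pi\supset B$ be the stabiliser of $\langle v_2,v_3\rangle$. Its Levi factor $L_\beta\cong GL_2$ has roots $\pm\beta$, and its character group is $\mathbb Z\omega_1$. For $m\in\mathbb Z$ put
$$W_m=R\mathrm{Ind}_\Pi^G\big(\mathrm{St}_\beta(m\omega_1)\big)=R\mathrm{Ind}_B^G\,k\big(m\omega_1+(p-1)\omega_2\big).$$
Then $W_{-1}=0$. For $m\ge0$, Kempf's theorem and Serre duality on $G/\Pi=\mathbb P^2$ give
$$W_m=\nabla(m,p-1),\qquad W_{-m-p-2}=W_m^*[-2]. \tag{6.1}$$

**Lemma 6.2.** The module $W_m$ is pure for every $m\ge0$.

*Proof.* In the notation of (F4), $W_m$ has character $[m+p+1,p,0]$. Suppose $m\not\equiv-1\pmod p$. Then the residue of the first entry differs from that of the other two. Hence $W_{m+1}$ is a whole linkage component of $V\otimes W_m$, and $W_{m-1}$ is a whole linkage component of $V^*\otimes W_m$.

We use induction on $m$. The module $W_0=S^{p-1}V^*$ is tilting. If $p\nmid m$, then $W_m\mid V\otimes W_{m-1}$, so $W_m$ is pure.

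Let $m=pl$ with $l\geq1$. Tensor the Koszul complex of the surjection $V\to k(\omega_1)$ with $\mathrm{St}_\beta$, twist, and induce from $\Pi$ to $G$. Since $m-3\ge-1$, all terms are acyclic for induction. We obtain an exact sequence
$$0\to W_{m-3}\to V^*\otimes W_{m-2}\to V\otimes W_{m-1}\to W_m\to0.$$
The first map is the inclusion of a linkage component, so it splits. Its cokernel $M'$ is a summand of $V^*\otimes W_{m-2}$, and is pure by induction.

By (F2), $W_{m-1}=\mathrm{St}\otimes\nabla(l-1,0)^{(1)}$. So $h^j(V\otimes W_{m-1})\in\mathcal P$ for every $j$. Since
$$h^j(W_m)\mid h^j(V\otimes W_{m-1})\oplus h^{j+1}(M'),$$
the module $W_m$ is pure. $\square$

By symmetry, $\nabla(p-1,m)$ is also pure. Let $\mathcal W_N$ consist of $k$, the modules $\nabla(m,p-1)$ and $\nabla(p-1,m)$ for $0\le m\le N$, and their duals. Put
$$\zeta(N)=\max\{\sigma_j(M): M\in\mathcal W_N,\ |j|\le N\}.$$
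For $N\ge1$, these modules have dimension at most $CN^2$ and norm at most $CN$. Lemma 6.1, (S3) and Proposition 5.2 therefore give
$$\zeta(N)\le CN^9s_{r-1}(CN). \tag{6.2}$$

### Reduction to pure modules

**Proposition 6.3.** Let $r,N\ge1$, and let $M$ be a $G$-module. If $|M|\le N$ and $|j|\le N$, then
$$\sigma_j(M)\le CN^{11}\,\dim M\cdot s_{r-1}(CN).$$

*Proof.* Each estimate below is asserted for all $N\ge1$ and all $m,\chi,j$ with $|m|,|\chi|,|j|\le N$.

*Step 1.* We have $\sigma_j(W_m)\le C\zeta(CN)$. For $m\ge0$ and for $m\le-p-2$ this follows from (6.1). For the finitely many other values of $m$, apply (S2) with $Z=W_m$ and $X=k$.

*Step 2.* For every $Y\in D^b(\Pi\text{-mod})$ there is a constant $C_Y$, independent of $r$ and $N$, such that
$$\sigma_j\big(R\mathrm{Ind}_\Pi^G(\mathrm{St}_\beta\otimes Y(m\omega_1))\big)\le C_Y\,\zeta(C_YN).$$

By (S1), the objects $Y$ with this property form a thick subcategory. By Step 1 and (S2), it contains $T(i\omega_1)$, the twist of $T$ by $i\omega_1$, for every $T\in\mathcal T$ and $i\in\mathbb Z$.

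The thick subcategory generated by these twists is closed under tensor products. It contains all characters of $\Pi$. It also contains the kernel of $V\to k(\omega_1)$, which is the natural module of $L_\beta$. Every indecomposable tilting $GL_2$-module is a summand of a tensor power of the natural module, twisted by a character. So this subcategory contains all tilting $L_\beta$-modules, and hence all simple $\Pi$-modules. It is therefore the whole of $D^b(\Pi\text{-mod})$.

*Step 3.* Apply Step 2 to the finitely many objects
$$Y=R\mathrm{Ind}_B^\Pi\,Y_0((b-p+1)\omega_2),\qquad Y_0\in\{k,E_\alpha\},\quad0\le b<p.$$
By the tensor identity we obtain
$$\sigma_j(E_\beta(\chi)),\ \sigma_j(E_{\alpha\beta}(\chi))\le C\zeta(CN)\qquad\text{if }0\le\langle\chi,\beta^\vee\rangle<p. \tag{6.3}$$

*Step 4.* For each triple in Lemma 5.1, the sequence (5.2) gives
$$\big|\sigma_j(E'(\chi))-\sigma_{j+2}(E'(\chi-p\eta))\big|\le\sum_{i=j}^{j+2}\Big(\sigma_i(E(\chi))+\sigma_i(E(\chi-\eta))\Big).$$
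Thus we may replace $(\chi,j)$ by $(\chi\mp p\eta,\,j\pm2)$, with an error controlled by $E$. We use this three times. Each time we make at most $CN$ moves, so all weights and degrees stay bounded by $CN$.

First take $(E_{\alpha\beta},E_G,\gamma)$. The error is zero by (S4). Since $\langle\gamma,\beta^\vee\rangle=1$, we can move $\chi$ into the range of (6.3). Hence
$$\sigma_j(E_{\alpha\beta}(\chi))\le C\zeta(CN).$$

Next take $(E_\beta,E_{\alpha\beta},\alpha)$. Each move has error at most $C\zeta(CN)$. Since $\langle\alpha,\beta^\vee\rangle=-1$, we can again reach the range of (6.3). Hence
$$\sigma_j(E_\beta(\chi))\le CN\zeta(CN).$$
By symmetry the same bound holds for $E_\alpha(\chi)$.

Finally take $(k,E_\alpha,\alpha)$ and $(k,E_\beta,\beta)$. Each move has error at most $CN\zeta(CN)$. We can move $\chi$ into a fixed finite set of representatives for the weight lattice modulo $p\mathbb Z\alpha+p\mathbb Z\beta$. For these representatives, (S2) with $X=k$ gives the bound $C\zeta(CN)$. Hence
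$$\sigma_j(k(\chi))\le CN^2\zeta(CN).$$

Now filter the restriction of $M$ to $B$ by characters, and apply (6.2). $\square$

## 7. Proofs of the main results

**Theorem 7.1.** If $N\geq1$ and $|\lambda|\le N$, then
$$\dim T(\lambda)\le\sum_j\dim h^j(L(\lambda))\le\exp\big(C\log^2(2N)\big).$$

*Proof.* The alternating sum of the characters of the $h^j(L(\lambda))$ is $\operatorname{ch}L(\lambda)$. In the basis of tilting characters, $\operatorname{ch}T(\lambda)$ has coefficient $1$ in $\operatorname{ch}L(\lambda)$. So $T(\lambda)$ is a summand of some $h^j(L(\lambda))$. This proves the first inequality.

We have $\dim L(\lambda)\le CN^3$. By Lemma 4.1, only degrees $|j|\le N$ occur in the minimal complex of $L(\lambda)$. So (S3) and Propositions 5.2 and 6.3 give a constant $C_0\ge1$ such that
$$s_r(N)\le C_0N^{15}\,s_{r-1}(C_0N)\qquad\text{for all }r,N\ge1.$$
Iterating down to $s_0=1$ gives
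$$s_r(N)\le\prod_{i=0}^{r-1}C_0\,(C_0^{\,i}N)^{15}\le\exp\big(C(r^2+r\log N)\big).$$
Take $r=\lceil\log_p(3N)\rceil$. By Lemma 4.1 and (2.1), we have $\sum_j\dim h^j(L(\lambda))\le2s_r(N)$. The second inequality follows. $\square$

**Proof of Theorem A.** The case $a=0$ is trivial, so let $a\ge1$. Put
$$u=\frac{a+1}{b+1},\qquad t=\lfloor\log_p(b+1)\rfloor,\qquad a'+1=\Big\lfloor\frac{a+1}{p^t}\Big\rfloor,\qquad b'+1=\Big\lfloor\frac{b+1}{p^t}\Big\rfloor.$$
Then $0\le b'\le p-2$ and $u/2\le a'+1\le pu$.

Applying (F3) $t$ times expresses $T(a,b)$ as the tensor product of $T(a',b')^{(t)}$ with $t$ modules of bounded dimension. Hence
$$0\le\log\dim T(a,b)-\log\dim T(a',b')\le C\log(a+1). \tag{7.1}$$
Theorem 7.1 gives $\log\dim T(a',b')\le C(1+\log^2u)$. Since $\log(a+1)\ge\log2$, the upper bound follows.

For the lower bound, we first show that
$$T(m+1,l-1)\mid V^*\otimes T(m,l)\qquad(m\geq0,\ 1\le l\le p-2). \tag{7.2}$$
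Grade modules by the central torus of $L_\beta$. The top graded piece of $T(\lambda)$ is the indecomposable tilting $L_\beta$-module of highest weight $\lambda$ [Do, Proposition 1.5]. By the Clebsch–Gordan rule, which applies because $l\le p-2$, the top piece of $V^*\otimes T(m,l)$ is the sum of two indecomposables. Their highest weights are $(m,l+1)$ and $(m+1,l-1)$. This proves (7.2).

By (7.2), we have $\dim T(a',b')\ge3^{-b'}\dim T(a'+b',0)$. Theorem B, Mahler's estimate and (7.1) now give
$$\log\dim T(a,b)\ge c\log^2u-C$$
for some $c>0$. Also $\log\dim T(a,b)\ge\log(a+1)\ge\log2$. A suitable positive combination of these two inequalities gives the lower bound. $\square$

**Proof of Corollary C.** Let $\lambda,\mu\vdash n$ have at most three rows, with $\mu$ $p$-regular. Schur–Weyl duality [Do, Er] gives
$$[S^\lambda:D^\mu]=(T(\mu):\nabla(\lambda)),\qquad[V^{\otimes n}:D^\mu]=\dim T(\mu).$$
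No other $D^\mu$ occurs in $S^\lambda$ or in $V^{\otimes n}$, and $D^{(n)}$ is the trivial module.

There are at most $Cn^2$ such partitions, and each $\nabla(\lambda)$ has dimension at most $Cn^3$. So the upper bounds in (1) and (2) follow from Theorem 7.1. The lower bounds follow from Theorem B, because
$$[V^{\otimes n}:D^{(n)}]=\dim T(n,0)\le Cn^5\max_\lambda\,[S^\lambda:D^{(n)}].$$

For (3), the restriction of $T(\lambda)$ to a Levi subgroup contains the tilting module of that subgroup with highest weight $\lambda$, by (F1). Choose a dominant weight $\lambda$ whose restriction to the $A_2$ subsystem is a positive multiple of $\omega_1$, and apply Theorem B to the multiples of $\lambda$. $\square$
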